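\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}

\title[Uniqueness of tangent maps]{Uniqueness of tangent maps for harmonic and biharmonic maps with non-isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a minimizing map from an $m$-dimensional domain into a closed real analytic manifold. We prove that the tangent map of $u$ is unique outside a set of Hausdorff dimension at most $m-4$ for the Dirichlet energy, and at most $m-6$ for the extrinsic biharmonic energy. No assumption is made on the singular set or on the tangent maps. For stationary maps, we prove that a strong cylindrical tangent map with smooth section is unique at almost every point of the corresponding stratum. We also show that limits of minimizing biharmonic maps are minimizing.
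\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness of tangent maps at singularities that need not be isolated. Let $\Omega\subset\Real^m$ be open and let $N$ be a closed real analytic submanifold of $\Real^p$. We treat together the two energies
\begin{equation*}
E(u)=\int_\Omega e(u),\qquad e(u)=\abs{\nabla u}^2\quad(\ell=1),\qquad e(u)=\abs{\Delta u}^2\quad(\ell=2),
\end{equation*}
defined on $W^{\ell,2}(\Omega,N)$, where $m\geq 2\ell+1$. Their critical points are the harmonic maps and the (extrinsic) biharmonic maps. A critical point is \emph{stationary} if it is also critical for deformations of the domain. A map is \emph{minimizing} if no change on a compact subset of $\Omega$ lowers its energy.

Put $u_{z,\rho}(X)=u(z+\rho X)$. A \emph{tangent map} at $z$ is a weak limit in $W^{\ell,2}_{loc}(\Real^m)$ of a sequence $u_{z,\rho_i}$ with $\rho_i\to0$. We call it \emph{strong} if the convergence is strong. A map on $\Real^m$ is \emph{$k$-symmetric} if it is homogeneous of degree zero and invariant under the translations in a $k$-dimensional subspace.

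The singular set of a minimizing map has dimension at most $m-2\ell-1$. This is due to Schoen and Uhlenbeck \cite{SU} for $\ell=1$, and to Scheven \cite{Sch} for $\ell=2$, after the work of Chang, Wang and Yang \cite{CWY} and Wang \cite{Wa}. Simon \cite{S83} proved for $\ell=1$ that a tangent map which is smooth away from the origin is unique, and Chen and Yin \cite{CY} proved this for $\ell=2$. Examples of White \cite{Wh} and Hirsch \cite{Hi} show that Simon's theorem fails for targets that are only smooth.

The smoothness hypothesis in these theorems is automatic only when $m=2\ell+1$. Much less is known in higher dimensions. For minimizing harmonic maps into analytic targets, Simon \cite{S95} proved that the singular set is rectifiable and that the tangent map is unique at $\mathcal H^{m-3}$-almost every point. Naber and Valtorta \cite{NV} proved that the singular strata of a stationary harmonic map are rectifiable, and Guo, Jiang, Xiang and Zheng \cite{GJXZ} did the same for biharmonic maps. These two papers give almost everywhere uniqueness of the plane of symmetry, but not of the tangent map. For biharmonic maps we know of no uniqueness theorem for tangent maps with non-isolated singularities.

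Our main result lowers the dimension of the exceptional set by one, for both energies.

\begin{thm}\label{thm:main}
Let $u:\Omega\to N$ be a minimizing harmonic map $(\ell=1)$ or a minimizing biharmonic map $(\ell=2)$. There is a set $\mathcal Z\subset\Omega$ with
\begin{equation*}
\dim_{\mathcal H}\mathcal Z\leq m-2\ell-2,
\end{equation*}
empty if $m=2\ell+1$, such that $u$ has a unique tangent map $\Phi_z$ at every $z\in\Omega\setminus\mathcal Z$. The map $\Phi_z$ is $(m-2\ell-1)$-symmetric, and there are $C,\beta>0$, depending on $z$, such that for small $\rho$
\begin{equation}\label{eqn:rate}
\norm{u_{z,\rho}-\Phi_z}_{L^2(B_1)}\leq C\abs{\log\rho}^{-\beta}.
\end{equation}
Moreover, $\sing u\setminus\mathcal Z$ is contained in countably many $C^1$ submanifolds of dimension $m-2\ell-1$.
\end{thm}

We do not decide whether uniqueness can fail on $\mathcal Z$. A minimizer remains minimizing when dummy variables are added. Hence a smaller bound for the dimension of the set of non-uniqueness, for any one $m\geq 2\ell+2$, would give uniqueness at every point in dimension $2\ell+2$.

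Theorem \ref{thm:main} follows from a result on stationary maps. For $0\leq k\leq m-2\ell-1$, a \emph{regular $k$-cylinder} is a stationary map $\Phi:\Real^m\to N$ which is $k$-symmetric with respect to a subspace $V$ and smooth on $\Real^m\setminus V$. We call $V$ its axis.

\begin{thm}\label{thm:stationary}
Let $u:\Omega\to N$ be stationary and let $0\leq k\leq m-2\ell-1$.

{\rm (A)} Let $A\subset\Omega$ be a Borel set. Suppose that for each $z\in A$, every sequence $u_{z,\rho_i}$ with $\rho_i\to0$ has a strongly convergent subsequence, and every $k$-symmetric tangent map at $z$ is a regular $k$-cylinder. Then, outside a subset of $A$ of Hausdorff dimension at most $k-1$ (empty if $k=0$), the tangent map is unique and $k$-symmetric, and \eqref{eqn:rate} holds.

{\rm (B)} Let $\Gamma\subset\Omega$ be a countably $k$-rectifiable Borel set. For $\mathcal H^k$-almost every $z\in\Gamma$ the following is true: if one strong tangent map at $z$ is a regular $k$-cylinder, then it is the only tangent map at $z$, and \eqref{eqn:rate} holds.
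\end{thm}

By \cite{NV,GJXZ}, one may take for $\Gamma$ the $k$-th singular stratum of $u$. For $k=0$, part (B) gives back the theorems of Simon and of Chen and Yin. No stability or integrability of the cylinder is required.

Chen and Yin \cite{CY} record as an open problem whether a limit of minimizing biharmonic maps is minimizing. We answer this too. The proof does not use analyticity and is independent of the theorems above.

\begin{thm}\label{thm:limit}
A weak limit in $W^{2,2}(\Omega,N)$ of minimizing biharmonic maps is minimizing. In particular, tangent maps of minimizing biharmonic maps are minimizing.
\end{thm}

Let us describe the proof of Theorem \ref{thm:stationary}. Write $\Real^m=\Real^n_x\times\Real^k_y$ and let $\Phi=\varphi(x/\abs{x})$ be a regular cylinder. If $k>0$, then $\Phi$ is singular on $S^{m-1}$, and the {\L}ojasiewicz--Simon inequality is available only on $S^{n-1}$. We show that the monotone density $\Theta$ nevertheless satisfies
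\begin{equation}\label{intro:key}
\abs{\Theta(u)-\Theta(\Phi)}^{2-2\gamma}\leq C\left(\norm{x\cdot\nabla_xu}_{W^{\ell-1,2}}^2+\norm{\nabla_yu}_{W^{\ell-1,2}}^2\right)
\end{equation}
for all stationary $u$ near $\Phi$. The idea of using the first variation to compare the density with the energy of the sections on $S^{n-1}$ is Simon's (\cite{S95} and Chapter 4 of \cite{S96}). For $\ell=2$ it requires an exact cancellation among the lower order terms. We control the region near the axis, where $u$ may be far from $\Phi$, by a Hardy inequality.

As in \cite{S95,NV}, the right hand side of \eqref{intro:key} is bounded by the drop of the density at $k+1$ points in general position. If the exceptional set had dimension greater than $k-1$, a Frostman measure on it would supply such points at a positive proportion of the scales. Since the density is monotone, this is enough to give
\begin{equation*}
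\Theta(z,\rho)-\Theta(z)\leq C\abs{\log\rho}^{-1-2\beta}
\end{equation*}
at all scales, and uniqueness follows.

Section \ref{sec:pre} lists the known results that we use. We prove \eqref{intro:key} in Section \ref{sec:LS} and derive the decay of the density in Section \ref{sec:decay}. Theorems \ref{thm:stationary} and \ref{thm:main} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:limit} in the appendix.

\section{Preliminaries on harmonic and biharmonic maps}\label{sec:pre}

\subsection{$\eps$-regularity and compactness}

\begin{lem}[\cite{Be} for $\ell=1$; \cite{Wa,St,Sch} for $\ell=2$]\label{lem:eps}
There are $\eps_0>0$ and constants $C_j$, depending on $m$ and $N$, such that a stationary map $u$ on $B_1$ with $\norm{\nabla u}_{W^{\ell-1,2}(B_1)}\leq\eps_0$ is smooth on $B_{1/2}$ and satisfies $\abs{\nabla^ju}\leq C_j$ there for all $j$.
\end{lem}

We use two standard consequences. First, $\mathcal H^{m-2\ell}(\sing u)=0$ for stationary $u$. Second, a strong $W^{\ell,2}_{loc}$ limit of stationary maps is stationary, and the convergence is smooth away from the singular set of the limit.

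\begin{lem}\label{lem:bound}
{\rm (1)} Let $u$ be stationary in $\Omega$ and let $K\subset\Omega$ be compact. Then $\norm{u_{z,\rho}}_{W^{\ell,2}(B_1)}\leq\Lambda$ for all balls $B_\rho(z)\subset K$, where $\Lambda$ depends only on $K$, $\Omega$, $N$ and a bound for $\norm{u}_{W^{\ell,2}(\Omega)}$.

{\rm (2)} A sequence of minimizing maps which is bounded in $W^{\ell,2}(\Omega)$ has a subsequence converging strongly in $W^{\ell,2}_{loc}(\Omega)$.
\end{lem}

For $\ell=1$ see \cite{SU,Lu}. For $\ell=2$ see Lemma A.2 and Theorem 1.5 of \cite{Sch}, and Section 2 of \cite{GJXZ}.

\subsection{First variation and density}

A stationary map satisfies, for every $\xi\in C_c^\infty(\Omega,\Real^m)$,
\begin{equation*}
\int e(u)\operatorname{div}\xi=
\begin{cases}
\int 2\,\partial_iu\cdot\partial_ju\,\partial_i\xi^j,&\ell=1,\\
\int\Delta u\cdot(4\,\partial_{ij}u\,\partial_i\xi^j+2\,\partial_ju\,\Delta\xi^j),&\ell=2.
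\end{cases}
\end{equation*}
Write $X=(x,y)\in\Real^n\times\Real^k$, where $n=m-k$, and put $r=\abs{x}$ and $Z=x\cdot\nabla_x=r\partial_r$. The choice $\xi=\zeta\,(x,0)$ with $\zeta\in C_c^\infty(\Omega)$ gives
\begin{equation}\label{eqn:variation}
\int\big((n-2\ell)\zeta+Z\zeta\big)e(u)=
\begin{cases}
\int 2(\nabla\zeta\cdot\nabla u)\cdot Zu-2\zeta\abs{\nabla_yu}^2,&\ell=1,\\
\int\Delta u\cdot(4\nabla\zeta\cdot\nabla Zu+2\Delta\zeta\,Zu-4\zeta\Delta_yu),&\ell=2.
\end{cases}
\end{equation}
This includes the case $n=m$, in which $Z=X\cdot\nabla$.

Next we recall the monotonicity formula, centered at the origin. For $\ell=1$ set $I(\rho)=\rho^{2-m}\int_{B_\rho}e(u)$. For $\ell=2$ set
\begin{equation*}
I(\rho)=\rho^{4-m}\int_{B_\rho}e(u)+\rho^{3-m}\int_{\partial B_\rho}\left(X\cdot\nabla\abs{\nabla u}^2+4\abs{\nabla u}^2-4\rho^{-2}\abs{X\cdot\nabla u}^2\right).
\end{equation*}
For almost all $\rho'<\rho$ we have $I(\rho)-I(\rho')=\int_{B_\rho\setminus B_{\rho'}}\mathcal R$, where
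\begin{equation*}
\mathcal R=\frac{2\abs{X\cdot\nabla u}^2}{\abs{X}^m}\quad(\ell=1),\qquad
\mathcal R=\frac{4\abs{\nabla(X\cdot\nabla u)}^2}{\abs{X}^{m-2}}+\frac{4(m-2)\abs{X\cdot\nabla u}^2}{\abs{X}^m}\quad(\ell=2).
\end{equation*}
See \cite{S96} for $\ell=1$ and \cite{CWY,An} for $\ell=2$.

We work with an average of $I$. Fix a radial, radially nonincreasing function $\psi\in C_c^\infty(B_1)$ with $\psi=1$ on $B_{1/2}$. Define smooth radial functions $h$ and $g$ by
\begin{equation*}
\nabla\psi=hX,\qquad g=\Delta\psi-4h.
\end{equation*}
Let $\Theta(u)=-\int_0^1I(s)\psi'(s)s^{m-2\ell}ds$. Fubini's theorem and an integration by parts give
\begin{equation}\label{eqn:theta}
\Theta(u)=\int\psi\,e(u)+(\ell-1)\int\left(g\abs{\nabla u}^2+4h\abs{X}^{-2}\abs{X\cdot\nabla u}^2\right).
\end{equation}
Thus $\Theta$ is rotation invariant and continuous on $W^{\ell,2}(B_1)$. For a fixed map $u$ we write $\Theta(z,\rho)=\Theta(u_{z,\rho})$. This is nondecreasing in $\rho$, and for $\rho'<\rho/2$,
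\begin{equation}\label{eqn:mono}
\Theta(0,\rho)-\Theta(0,\rho')\geq c\int_{B_{\rho/2}\setminus B_{\rho'}}\mathcal R .
\end{equation}
By Lemma \ref{lem:bound}, the limit $\Theta(z)=\lim_{\rho\to0}\Theta(z,\rho)$ is finite. It is upper semicontinuous in $z$. By \eqref{eqn:mono} every tangent map is homogeneous. A strong tangent map $\Phi$ at $z$ satisfies $\Theta(\Phi)=\Theta(z)$.

\subsection{Sections of a cylinder}

From now on $n\geq2\ell+1$. Let $\nabla_S$ and $\Delta_S$ be the gradient and the Laplacian in the variable $x/\abs{x}\in S^{n-1}$. For a map $w$ on $S^{n-1}$, define
\begin{align*}
F(w)&=\int_{S^{n-1}}\abs{\nabla_Sw}^2,&\mathcal Lw&=\Delta_Sw&&(\ell=1),\\
F(w)&=\int_{S^{n-1}}\abs{\Delta_Sw}^2+2(n-4)\abs{\nabla_Sw}^2,&\mathcal Lw&=\Delta_S^2w-2(n-4)\Delta_Sw&&(\ell=2).
\end{align*}
Up to a constant factor, the gradient of $F$ on maps into $N$ is the part $(\mathcal Lw)^\top$ of $\mathcal Lw$ tangent to $N$. We have
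\begin{equation}\label{eqn:polar}
r^2\Delta=\Delta_S+L,\qquad L=Z^2+(n-2)Z+r^2\Delta_y,
\end{equation}
and $r^4\Delta^2=\big(\Delta_S+(Z-2)^2+(n-2)(Z-2)+r^2\Delta_y\big)(\Delta_S+L)$. Hence in both cases
\begin{equation}\label{eqn:split}
r^{2\ell}\Delta^\ell u=\mathcal Lu+\mathcal T(Zu,\nabla_yu),
\end{equation}
where $\mathcal T$ is a linear differential operator of order $2\ell-1$ with coefficients smooth in $\{r>0\}$. The Euler--Lagrange equation for a smooth map says that $\Delta^\ell u$ is normal to $N$. Therefore the section $\varphi$ of a regular cylinder $\Phi=\varphi(x/\abs{x})$ is a critical point of $F$.

The analyticity of $N$ enters only through the next lemma.

\begin{lem}[\cite{S83} and Section 3.14 of \cite{S96} for $\ell=1$; Lemma 3.1 of \cite{CY} for $\ell=2$]\label{lem:loja}
Let $\varphi:S^{n-1}\to N$ be a smooth critical point of $F$. There are $\gamma\in(0,1/2]$ and $C>0$ such that every $w:S^{n-1}\to N$ sufficiently close to $\varphi$ in $C^5$ satisfies
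\begin{equation*}
\abs{F(w)-F(\varphi)}^{1-\gamma}\leq C\norm{(\mathcal Lw)^\top}_{L^2(S^{n-1})}.
\end{equation*}
\end{lem}

In particular, $F$ is locally constant on the set of its smooth critical points. This set is separable in the $C^5$ topology, so $F$ takes only countably many values on it.

\section{A {\L}ojasiewicz--Simon inequality near a cylinder}\label{sec:LS}

We measure the failure of cylindrical symmetry of a map $u$ on $B_{20}$ by
\begin{equation*}
D=D(u)=\norm{Zu}^2_{W^{\ell-1,2}(B_{20})}+\norm{\nabla_yu}^2_{W^{\ell-1,2}(B_{20})}.
\end{equation*}
This section proves the following precise form of \eqref{intro:key}.

\begin{lem}\label{lem:key}
Let $\Phi=\varphi(x/\abs{x})$ be a regular $k$-cylinder. There are $\delta>0$, $\gamma\in(0,1/2]$ and $C>0$ such that every stationary $u:B_{20}\to N$ with $\norm{u-\Phi}_{W^{\ell,2}(B_{20})}\leq\delta$ satisfies
\begin{equation*}
\abs{\Theta(u)-\Theta(\Phi)}^{2-2\gamma}\leq C\,D(u).
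\end{equation*}
\end{lem}

Throughout the section we put
\begin{equation*}
G=r^{2-2\ell}\left(\abs{Zu}^2+\abs{\nabla_yu}^2\right)+(\ell-1)\left(\abs{\nabla Zu}^2+\abs{\nabla\nabla_yu}^2\right).
\end{equation*}
Using Hardy's inequality in $\Real^n$ when $\ell=2$, we have
\begin{equation}\label{eqn:G}
\int_{B_{13}}G\leq CD.
\end{equation}

\subsection{The density in terms of sections}

Write $F_u(r,y)$ for the value of $F$ on the section $\omega\mapsto u(r\omega,y)$, and let $d\nu=r^{n+1-2\ell}\,dr\,dy$.

\begin{lem}\label{lem:identity}
If $u$ is stationary in $B_{20}$, then
\begin{equation*}
(n-2\ell)\,\Theta(u)=-\int hF_u\,d\nu+O(D),
\end{equation*}
where $\abs{O(D)}\leq CD$ and $C$ depends only on $m$ and $\psi$.
\end{lem}

\begin{proof}
We use \eqref{eqn:variation} with $\zeta=\psi$. Note that $Z\psi=hr^2$ and $\nabla\psi\cdot\nabla=h(Z+y\cdot\nabla_y)$.

If $\ell=1$, the right hand side of \eqref{eqn:variation} is $O(D)$. The claim then follows from $r^2e(u)=\abs{\nabla_Su}^2+\abs{Zu}^2+r^2\abs{\nabla_yu}^2$.

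Let $\ell=2$, and put $\mathcal K=2\nabla\psi\cdot\nabla+\Delta\psi$. By \eqref{eqn:variation} and \eqref{eqn:polar},
\begin{equation}\label{eqn:three}
\begin{split}
(n-4)\int\psi\,e(u)&=\int\Delta u\cdot\left(-hr^2\Delta u+2\mathcal KZu-4\psi\Delta_yu\right)\\
&=-\int hr^{-2}\abs{\Delta_Su}^2+J_1+J_2,
\end{split}
\end{equation}
where
\begin{align*}
J_1&=\int r^{-2}\Delta_Su\cdot\mathcal Pu,\qquad\mathcal P=-2hL+2\mathcal KZ-4\psi\Delta_y,\\
J_2&=\int r^{-2}Lu\cdot\left(-hLu+2\mathcal KZu-4\psi\Delta_yu\right).
\end{align*}
We estimate $J_1$ and $J_2$ for an arbitrary $u\in W^{2,2}(B_{20},\Real^p)$. By Hardy's inequality they are continuous quadratic forms on this space. Since $n\geq5$, smooth maps that vanish near $\{r=0\}$ are dense, and we may assume that $u$ is such a map.

On $B_1$, each of the quantities
\begin{equation*}
r^{-1}Lu,\quad r^{-1}\mathcal KZu,\quad\partial_ru,\quad\nabla_y\partial_ru,\quad\Delta_yu
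\end{equation*}
is bounded by $CG^{1/2}$. Here we use $r^{-1}Z^2u=\partial_rZu$ and $r^{-1}\nabla_yZu=\partial_r\nabla_yu$. So the first two terms of $J_2$ are $O(D)$. In the third we integrate by parts in $r$ and then in $y$:
\begin{equation*}
\int\psi r^{-2}Lu\cdot\Delta_yu=\int\left(\psi\abs{\Delta_yu}^2-\partial_r\psi\,\partial_ru\cdot\Delta_yu+\nabla_y(\psi\,\partial_ru)\cdot\nabla_y\partial_ru\right).
\end{equation*}
Hence $J_2=O(D)$.

The operator $\mathcal P$ is a sum of terms $aY$ and $aYY'$, where $Y,Y'\in\{Z,\partial_{y_1},\dots,\partial_{y_k}\}$ and $a$ is a smooth function of $(r,y)$ supported in $B_1$. These vector fields commute with $\nabla_S$. With $t=\abs{\nabla_Su}^2$, we have for fixed $(r,y)$
\begin{align*}
\int_{S^{n-1}}\Delta_Su\cdot Yu&=-\frac12\int_{S^{n-1}}Yt,\\
\int_{S^{n-1}}\Delta_Su\cdot YY'u&=-\frac12\int_{S^{n-1}}YY't+\int_{S^{n-1}}\nabla_SYu\cdot\nabla_SY'u.
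\end{align*}
Since $r^{-1}\abs{\nabla_SYu}\leq G^{1/2}$, it follows that
\begin{equation*}
J_1=-\frac12\int t\,\mathcal P^*(r^{-2})+O(D),
\end{equation*}
where $\mathcal P^*$ is the formal adjoint for Lebesgue measure on $\Real^m$.

The operator $r^{-2}L$ is symmetric and agrees with $\Delta$ on functions of $(r,y)$. Also $\mathcal K^*=-\mathcal K$, $Z^*=-Z-n$ and $\mathcal Kr^{-2}=gr^{-2}$. Therefore
\begin{equation*}
\mathcal P^*(r^{-2})=-2\Delta h+2r^{-2}(Z+n-2)g-4r^{-2}\Delta_y\psi.
\end{equation*}
Let primes denote derivatives with respect to $\tau=\abs{X}^2/2$. Then $g=(m-4)h+2\tau h'$ and $\Delta h=mh'+2\tau h''$, so that
\begin{equation*}
Zg=r^2(\Delta h-2h'),\qquad\Delta_y\psi=g-(n-4)h-r^2h'.
\end{equation*}
The terms containing $\Delta h$ and $h'$ cancel, and we obtain
\begin{equation*}
\mathcal P^*(r^{-2})=2(n-4)r^{-2}(g+2h).
\end{equation*}
Now \eqref{eqn:three} reads
\begin{equation*}
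(n-4)\int\left(\psi\,e(u)+gr^{-2}t\right)=-\int hr^{-2}\left(\abs{\Delta_Su}^2+2(n-4)t\right)+O(D).
\end{equation*}
Both $\abs{\nabla u}^2-r^{-2}t$ and $\abs{X\cdot\nabla u}^2$ are bounded by $CG$. By \eqref{eqn:theta}, the left hand side is thus $(n-4)\Theta(u)+O(D)$.
\end{proof}

For a regular cylinder we have $D=0$, so
\begin{equation}\label{eqn:cyl}
(n-2\ell)\,\Theta(\Phi)=-F(\varphi)\int h\,d\nu.
\end{equation}
Consequently \emph{the set $\mathcal D_k$ of densities of regular $k$-cylinders is countable.}

\subsection{An estimate away from the axis}

For $i=1,2,3$ let
\begin{equation*}
A_i=\left\{(x,y):\ (i+1)^{-1}<\abs{x}<i,\ \abs{y}<i\right\}.
\end{equation*}
Fix $\zeta\in C_c^\infty(A_3)$ with $\zeta\geq0$ and $\zeta=1$ near $\overline{A_2}$. For a map $U$ on $A_3$ define
\begin{align*}
\sigma(U)&=\int\zeta\abs{U-\Phi}^2+\abs{\int\zeta\,\big(e(U)-e(\Phi)\big)},\\
d(U)^2&=\norm{ZU}^2_{W^{\ell-1,2}(A_3)}+\norm{\nabla_yU}^2_{W^{\ell-1,2}(A_3)}.
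\end{align*}
Let $\gamma$ be the exponent of Lemma \ref{lem:loja} for $\varphi$.

\begin{lem}\label{lem:local}
For every $\Lambda$ there are $\eps,C>0$ with the following property. If $U$ is stationary in $A_3$, $\norm{U}_{W^{\ell,2}(A_3)}\leq\Lambda$ and $\sigma(U)\leq\eps$, then
\begin{equation*}
\abs{F_U(r,y)-F(\varphi)}\leq C\,d(U)^{1/(1-\gamma)}\qquad\text{for }\ \tfrac12<r<1,\ \abs{y}<1.
\end{equation*}
\end{lem}

\begin{proof}
Consider a sequence of such maps with $\sigma(U_i)\to0$. Every weak limit agrees with $\Phi$ on $\{\zeta>0\}$, and $\int\zeta e(U_i)\to\int\zeta e(\Phi)$. Since $e$ is a quadratic form, $\int\zeta e(U_i-\Phi)\to0$. Hence $U_i\to\Phi$ strongly in $W^{\ell,2}$ near $\overline{A_2}$; for $\ell=2$ we use the interior $L^2$ estimate for $\Delta$. By Lemma \ref{lem:eps}, the convergence is smooth on $\overline{A_2}$.

So if $\eps$ is small, then $U$ is smooth in $A_2$ and as close to $\Phi$ in $C^{10}(A_2)$ as we wish. In particular, Lemma \ref{lem:loja} applies to its sections.

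The Euler--Lagrange equation expresses $\Delta^\ell U$ as a smooth function of $U,\dots,\nabla^{2\ell-1}U$, and it is invariant under translations and dilations. Thus $\partial_{y_j}U$ and $X\cdot\nabla U$ solve the linearized equation. This is a homogeneous linear system with principal part $\Delta^\ell$ and coefficients bounded in $C^1(A_2)$. Interior estimates and the relation $Z=X\cdot\nabla-y\cdot\nabla_y$ give
\begin{equation*}
\norm{ZU}_{C^{2\ell-1}(A_1)}+\norm{\nabla_yU}_{C^{2\ell-1}(A_1)}\leq C\,d(U).
\end{equation*}
By \eqref{eqn:split}, $\abs{(\mathcal LU)^\top}\leq C\,d(U)$ on $A_1$. Lemma \ref{lem:loja} completes the proof.
\end{proof}

\subsection{The proof of Lemma \ref{lem:key}}

Let $T=\{(r,y):0<r\leq2,\ \abs{y}<3\}$. To $(r,y)\in T$ we attach the map $U=u_{(0,y),r}$ and the numbers
\begin{gather*}
\sigma(r,y)=\sigma(U),\qquad d(r,y)=d(U),\\
a(r,y)=\int_{1/2}^1\int_{\abs{y'}<1}\abs{F_U(r',y')-F(\varphi)}\,dy'dr'.
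\end{gather*}
We have $(0,y)+rA_3\subset B_{5r}(0,y)\subset B_{13}$. If $\delta\leq1$, Lemma \ref{lem:bound} bounds $\norm{U}_{W^{\ell,2}(A_3)}$ by a constant $\Lambda$ independent of $u$ and $(r,y)$. In particular, $\sigma$ and $a$ are bounded. Let $\eps$ be given by Lemma \ref{lem:local} for this $\Lambda$.

We first record two consequences of Fubini's theorem. By scaling,
\begin{equation*}
d(r,y)^2\,r^{n+1-2\ell}\leq Cr^{-k-1}\int_{(0,y)+rA_3}G.
\end{equation*}
A point $(x_0,y_0)$ lies in $(0,y)+rA_3$ only if $\abs{x_0}/3<r<4\abs{x_0}$ and $\abs{y-y_0}<3r$. With \eqref{eqn:G}, this gives
\begin{equation}\label{eqn:d}
\int_Td^2\,d\nu\leq CD.
\end{equation}
Next, $a(r,y)=r^{-k-1}\int_{r/2}^r\int_{\abs{y_0-y}<r}\abs{F_u(r_0,y_0)-F(\varphi)}\,dy_0dr_0$. If $r_0<1$ and $\abs{y_0}<1$, then $T$ contains all $(r,y)$ with $r_0<r<2r_0$ and $\abs{y-y_0}<r$. Hence
\begin{equation}\label{eqn:a}
\int_{\{r<1,\ \abs{y}<1\}}\abs{F_u-F(\varphi)}\,d\nu\leq C\int_Ta\,d\nu.
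\end{equation}

We now estimate the measure of the set where Lemma \ref{lem:local} does not apply. Differentiating with respect to the parameter $r$ gives
\begin{gather*}
r\frac{\partial}{\partial r}\int\zeta\abs{U-\Phi}^2=2\int\zeta\,(U-\Phi)\cdot(X\cdot\nabla U),\\
r\frac{\partial}{\partial r}\int\zeta\,e(U)=-\int\big((m-2\ell)\zeta+X\cdot\nabla\zeta\big)e(U).
\end{gather*}
By the case $n=m$ of \eqref{eqn:variation}, the last integral is at most $C\Lambda\norm{X\cdot\nabla U}_{W^{\ell-1,2}(A_3)}$ in absolute value. So $\sigma$ is locally Lipschitz in $r$, and $\abs{r\partial_r\sigma}\leq Cd$.

Choose $\delta$ so small that $D\leq1$ and $\sigma(2,y)\leq\eps/2$ for $\abs{y}<3$. The bounded function $w=(\sigma-\eps/2)_+$ then vanishes at $r=2$. Hardy's inequality on $(0,2)$ with the weight $r^{n+1-2\ell}$, together with \eqref{eqn:d}, yields
\begin{equation*}
\frac{\eps^2}{4}\,\nu\big(T\cap\{\sigma>\eps\}\big)\leq\int_Tw^2\,d\nu\leq\frac{4}{(n+2-2\ell)^2}\int_T(r\partial_rw)^2\,d\nu\leq CD.
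\end{equation*}
On $\{\sigma>\eps\}$ we use $a\leq C$, and elsewhere we use Lemma \ref{lem:local}. Since $1/(1-\gamma)\leq2$, H\"older's inequality and \eqref{eqn:d} give
\begin{equation*}
\int_Ta\,d\nu\leq CD+C\int_Td^{1/(1-\gamma)}\,d\nu\leq CD^{1/(2-2\gamma)}.
\end{equation*}
Lemma \ref{lem:identity}, \eqref{eqn:cyl} and \eqref{eqn:a} now imply $\abs{\Theta(u)-\Theta(\Phi)}\leq CD^{1/(2-2\gamma)}$.\qed

\section{Decay of the density at thick scales}\label{sec:decay}

Let $u$ be stationary in $\Omega$ and let $K\subset\Omega$ be compact. We use scales $\rho_j=\rho_0b^{-j}$, $j\geq0$, where $b\geq100$ is an integer and $200\rho_0<\dist(K,\partial\Omega)$. Constants may depend on these data, but not on $j$.

\subsection{The drop of the density}

For $z\in K$ define
\begin{equation*}
\eps_j(z)=\Theta(z,100\rho_j)-\Theta(z),\qquad W_j(z)=\sum_{i\geq0}2^{-i}\big(\eps_{j+i}(z)-\eps_{j+i+1}(z)\big).
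\end{equation*}
The functions $\eps_j$ are bounded on $K$ and decrease pointwise to zero. Clearly
\begin{equation}\label{eqn:W}
\eps_j-\eps_{j+1}\leq W_j\leq\eps_j,\qquad\sum_{i\geq j}W_i\leq2\eps_j.
\end{equation}
Apply \eqref{eqn:mono} to $u_{z,\rho_j}$. The integral of $\mathcal R$ over $B_{50b^{-i}}\setminus B_{50b^{-i-1}}$ is at most $C(\eps_{j+i}-\eps_{j+i+2})$. On this annulus the weights $\abs{X}^{-m}$ and $\abs{X}^{2-m}$ are at least $c2^i$. Summing over $i$, we get
\begin{equation}\label{eqn:radial}
\norm{X\cdot\nabla u_{z,\rho_j}}^2_{W^{\ell-1,2}(B_{50})}\leq CW_j(z).
\end{equation}
Since $\rho\,\partial_\rho u_{z,\rho}=X\cdot\nabla u_{z,\rho}$, it follows that
\begin{equation}\label{eqn:step}
\norm{u_{z,\rho}-u_{z,\rho_j}}_{L^2(B_1)}\leq CW_j(z)^{1/2}\qquad\text{for }\ \rho_{j+1}\leq\rho\leq\rho_j.
\end{equation}

\begin{lem}\label{lem:rate}
Suppose that $\sum_{j\in\mathcal I}\eps_j(z)^{1-\gamma}<\infty$ for some $\gamma\in(0,1)$ and some set $\mathcal I\subset\mathbb N$ of positive lower density. Then the tangent map at $z$ is unique and \eqref{eqn:rate} holds.
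\end{lem}

\begin{proof}
Since $\eps_j$ is nonincreasing, the hypothesis gives $J\eps_J^{1-\gamma}\leq C$. That is, $\eps_J\leq CJ^{-1-2\beta}$, where $1+2\beta=1/(1-\gamma)$. By the Cauchy--Schwarz inequality and \eqref{eqn:W},
\begin{equation*}
\sum_{J\leq j<2J}W_j^{1/2}\leq(2J\eps_J)^{1/2}\leq CJ^{-\beta}.
\end{equation*}
Summing over dyadic blocks, we find $\sum_{j\geq J}W_j^{1/2}\leq CJ^{-\beta}$. Now apply \eqref{eqn:step}.
\end{proof}

\subsection{Thick scales}

Let $\mu$ be a finite Borel measure on $K$ and let $\kappa\in(0,1)$. For each $j$, let $\mathcal Q_j$ be a finite partition of $K$ into Borel sets of diameter at most $\rho_j$. Write $Q_j(z)$ for the member of $\mathcal Q_j$ that contains $z$.

\begin{defn}
A set $Q\in\mathcal Q_j$ is \emph{thick} if $\mu(Q)>0$ and
\begin{equation*}
\mu\big(\{z'\in Q:\dist(z',P)>\kappa\rho_j\}\big)\geq\kappa\,\mu(Q)
\end{equation*}
for every affine subspace $P$ of dimension at most $k-1$. (For $k=0$ we only require $\mu(Q)>0$.) We call $j$ a \emph{thick scale} for $z$ if $Q_j(z)$ is thick.
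\end{defn}

The exponent in Lemma \ref{lem:key} depends on the cylinder. To handle all exponents at once, we define
\begin{equation*}
H_j=\sum_{q=2}^\infty2^{-q}\,W_j\,\eps_j^{\frac1q-1},\qquad\overline H_j(z)=H_j(z)+\frac{1}{\mu(Q_j(z))}\int_{Q_j(z)}H_j\,d\mu,
\end{equation*}
with the convention that terms with $\eps_j=0$ vanish. For $0<\gamma<1$,
\begin{equation*}
\sum_jW_j\eps_j^{\gamma-1}\leq\sum_i2^{-i}\sum_j(\eps_{j+i}-\eps_{j+i+1})\,\eps_{j+i}^{\gamma-1}\leq\frac2\gamma\,\sup_j\eps_j^\gamma.
\end{equation*}
So $\sum_jH_j$ is bounded on $K$. Since $\int\overline H_j\,d\mu=2\int H_j\,d\mu$, we conclude that
\begin{equation}\label{eqn:summable}
\sum_j\overline H_j(z)<\infty
\end{equation}
for $\mu$-almost every $z$. The term $q=2$ also shows that $W_j\leq CH_j$ on $K$.

\begin{lem}\label{lem:decay}
Let $z$ satisfy \eqref{eqn:summable}. Suppose that $u_{z,\rho_j}\to\Phi$ strongly in $W^{\ell,2}_{loc}(\Real^m)$ along an infinite set $\mathcal J$ of thick scales for $z$.

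{\rm (1)} The map $\Phi$ is $k$-symmetric.

{\rm (2)} If $\Theta$ is constant on $K$ and $\Phi$ is a regular $k$-cylinder, then there are $\gamma,C>0$ such that
\begin{equation*}
\eps_j(z)^{1-\gamma}\leq C\,\overline H_j(z)\qquad\text{for infinitely many }j\in\mathcal J.
\end{equation*}
\end{lem}

\begin{proof}
Let $j\in\mathcal J$ and $z_0=z$. By thickness we can choose $z_1,\dots,z_k\in Q_j(z)$ successively, so that $z_i$ has distance greater than $\kappa\rho_j$ from the affine span of $z_0,\dots,z_{i-1}$ and
\begin{equation}\label{eqn:choice}
H_j(z_i)\leq\kappa^{-1}\overline H_j(z).
\end{equation}
Put $S_j=\sum_{i=0}^kW_j(z_i)$. Then $S_j\leq C\overline H_j(z)\to0$.

Let $w_i=(z_i-z)/\rho_j$, and let $V_j$ be the span of $w_1,\dots,w_k$. We have $\abs{w_i}\leq1$, and every unit vector $v\in V_j$ is a combination of the $w_i$ with coefficients bounded in terms of $\kappa$ and $k$. By \eqref{eqn:radial} at $z_i$, and then by taking differences,
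\begin{equation}\label{eqn:span}
\norm{(X-w_i)\cdot\nabla u_{z,\rho_j}}^2_{W^{\ell-1,2}(B_{40})}+\norm{v\cdot\nabla u_{z,\rho_j}}^2_{W^{\ell-1,2}(B_{40})}\leq CS_j.
\end{equation}
Pass to a subsequence along which the $w_i$ converge. Then $V_j$ converges to a $k$-dimensional subspace $V$. By \eqref{eqn:span} and homogeneity, $\Phi$ is invariant under $V$. This proves (1).

In (2), $V$ is an axis of $\Phi$. This is trivial if $\Phi$ is constant. Otherwise the axis equals $\sing\Phi$, so it is invariant under $V$ and has the same dimension.

Choose coordinates with $V=\{x=0\}$, and rotations $O_j\to\mathrm{id}$ with $O_jV=V_j$. For each $i$, the maps $u_{z_i,\rho_j}\circ O_j=u_{z,\rho_j}(w_i+O_j\,\cdot)$ converge to $\Phi$ in $W^{\ell,2}(B_{20})$, because $\lim w_i\in V$. By \eqref{eqn:span} they satisfy $D\leq CS_j$. Moreover $\Theta(\Phi)=\Theta(z)=\Theta(z_i)$. For large $j$, Lemma \ref{lem:key} therefore gives
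\begin{equation*}
\eps_{j+1}(z_i)\leq\Theta(z_i,\rho_j)-\Theta(z_i)\leq CS_j^{1/(2-2\gamma)}.
\end{equation*}
Since $S_j\leq1$, we may decrease $\gamma$ so that $1/\gamma$ is an integer. By \eqref{eqn:W}, the same bound holds for $\bar\eps=\max_i\eps_j(z_i)$. If $\bar\eps=0$ there is nothing to prove. Otherwise we divide $\bar\eps^{\,2-2\gamma}\leq CS_j$ by $\bar\eps^{\,1-\gamma}$ and use \eqref{eqn:choice}:
\begin{equation*}
\eps_j(z)^{1-\gamma}\leq\bar\eps^{\,1-\gamma}\leq C\sum_{i=0}^kW_j(z_i)\,\eps_j(z_i)^{\gamma-1}\leq C\sum_{i=0}^kH_j(z_i)\leq C\,\overline H_j(z).\qedhere
\end{equation*}
\end{proof}

\subsection{Existence of thick scales}

The next lemma is a simple instance of the method of local entropy averages; compare \cite{SSS}. Let $\mathcal Q_j$ consist of the intersections of $K$ with the half-open cubes of the grid $m^{-1/2}\rho_j\mathbb Z^m$.

\begin{lem}\label{lem:thick}
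Let $k\geq1$ and $s>k-1$, and suppose that $\mu(B_\rho(z))\leq\rho^s$ for all balls. If $b$ is large, depending on $m$, $k$ and $s$, and $\kappa=b^{-m}$, then the thick scales have positive lower density for $\mu$-almost every $z$.
\end{lem}

\begin{proof}
Fix $s'\in(k-1,s)$. Let $Q\in\mathcal Q_j$ have positive measure, and let $p_1,\dots,p_{b^m}$ be the proportions of its measure carried by its subcubes of the next generation. By the Cauchy--Schwarz inequality, $\sum p_i^{1/2}\leq b^{m/2}$.

If $Q$ is not thick, then all but a proportion $\kappa$ of its measure lies within distance $\kappa\rho_j$ of an affine $(k-1)$-plane. This part of $Q$ meets at most $C_mb^{k-1}$ subcubes. For large $b$ we then have the better bound
\begin{equation*}
\sum p_i^{1/2}\leq(C_mb^{k-1})^{1/2}+(\kappa b^m)^{1/2}\leq b^{s'/2}.
\end{equation*}
Let $a_j(z)=m$ if $j$ is a thick scale for $z$, and $a_j(z)=s'$ otherwise. The two bounds show that the functions
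\begin{equation*}
M_J(z)=\prod_{j<J}\left(\frac{\mu(Q_{j+1}(z))}{\mu(Q_j(z))}\,b^{a_j(z)}\right)^{-1/2}
\end{equation*}
satisfy $\int M_{J+1}\,d\mu\leq\int M_J\,d\mu$. Hence $\sum J^{-2}M_J(z)<\infty$ for almost every $z$. Since $\mu(Q_J(z))\leq Cb^{-sJ}$, we get $\sum_{j<J}a_j(z)\geq sJ-O(\log J)$ at such a point. So the lower density of its thick scales is at least $(s-s')/m$.
\end{proof}

\section{The proofs of Theorems \ref{thm:stationary} and \ref{thm:main}}\label{sec:proof}

For an integer $q\geq2$, let $\mathcal G_q$ be the set of $z\in\Omega$ with $\dist(z,\partial\Omega)\geq2/q$ for which there is a $k$-symmetric map $\Phi_z$ such that
\begin{equation*}
\norm{u_{z,\rho}-\Phi_z}_{L^2(B_1)}\leq q\abs{\log\rho}^{-1/q}\qquad\text{for }0<\rho<1/q.
\end{equation*}
The map $z\mapsto u_{z,\rho}$ is continuous into $L^2(B_1)$, and the $k$-symmetric maps form a closed subset of this space. Therefore $\mathcal G_q$ is closed and $z\mapsto\Phi_z$ is continuous on it.

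\begin{proof}[Proof of Theorem \ref{thm:stationary} {\rm (A)}]
We must bound the dimension of the Borel set $\mathcal Z=A\setminus\bigcup_q\mathcal G_q$. Suppose that the claimed bound fails. If $k\geq1$, Frostman's lemma \cite{Ma} gives a compact set $K\subset\mathcal Z$ carrying a nonzero measure $\mu$ as in Lemma \ref{lem:thick}. If $k=0$, let $K$ be one point of $\mathcal Z$ and $\mu$ its Dirac mass. In either case, almost every $z$ satisfies \eqref{eqn:summable}, and its thick scales have positive lower density.

By Lemma \ref{lem:decay} (1) and the hypotheses on $A$, each such $z$ has a strong tangent map which is a regular $k$-cylinder. So $\Theta(z)$ lies in the countable set $\mathcal D_k$. We may thus restrict $\mu$ to a compact set of positive measure on which $\Theta$ is constant. Call this set $K$, and repeat the constructions of Section \ref{sec:decay} for the restricted measure. Fix $z\in K$ which satisfies \eqref{eqn:summable} and whose thick scales have positive lower density.

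We claim that there is an integer $q\geq2$ such that
\begin{equation}\label{eqn:claim}
\eps_j(z)^{1-1/q}\leq q\,\overline H_j(z)
\end{equation}
for all thick scales $j\geq q$. If not, there is for each $q$ a thick scale $j_q\geq q$ violating \eqref{eqn:claim}. Along a subsequence, $u_{z,\rho_{j_q}}$ converges strongly. The limit is $k$-symmetric by Lemma \ref{lem:decay} (1), hence a regular $k$-cylinder. By Lemma \ref{lem:decay} (2), $\eps_{j_q}(z)^{1-\gamma}\leq C\overline H_{j_q}(z)$ for infinitely many $q$. This implies \eqref{eqn:claim} for $j_q$ as soon as $q\geq\max(C,1/\gamma)$ and $\eps_{j_q}(z)\leq1$, which is a contradiction.

By \eqref{eqn:claim} and \eqref{eqn:summable}, Lemma \ref{lem:rate} applies at $z$. The unique tangent map is $k$-symmetric by Lemma \ref{lem:decay} (1). Thus $z\in\bigcup_q\mathcal G_q$, contradicting $z\in\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stationary} {\rm (B)}]
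The points in question lie in $\Gamma\cap\{\Theta\in\mathcal D_k\}$. Up to an $\mathcal H^k$-null set, this is a countable union of compact sets $K$, each of which is a Lipschitz graph over a subset $K'$ of a $k$-plane and has constant $\Theta$. Fix such a set $K$.

Let $\mu$ be the image of $\mathcal H^k$ on $K'$ under the graph map. Let $\mathcal Q_j$ consist of the parts of $K$ over the cubes of a grid of side $c\rho_j$, where $c$ is small in terms of the Lipschitz constant. The $\kappa\rho_j$-neighborhood of a $(k-1)$-plane projects onto a proportion at most $C\kappa$ of such a cube. So if $\kappa$ is small, the Lebesgue density theorem shows that for almost every $z\in K$ all large $j$ are thick. Fix such a $z$ satisfying \eqref{eqn:summable}, and suppose that the regular $k$-cylinder $\Phi$ is a strong tangent map at $z$.

We first note that if $s_i\to0$ and $u_{z,s_i}\to\Phi$ in $L^2(B_1)$, then the convergence is strong in $W^{\ell,2}_{loc}(\Real^m)$. Indeed, tangent maps are homogeneous, so $u_{z,\lambda s_i}\rightharpoonup\Phi$ for every $\lambda>0$. Also $\Theta(u_{z,\lambda s_i})\to\Theta(z)=\Theta(\Phi)$. The lower order terms in \eqref{eqn:theta} converge by Rellich's theorem. Hence $\int\psi\,e(u_{z,\lambda s_i}-\Phi)\to0$ for every $\lambda$, which gives strong convergence.

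The argument used for \eqref{eqn:claim} now yields an integer $q\geq2$ such that \eqref{eqn:claim} holds for all $j$ in
\begin{equation*}
\mathcal I=\{j\geq q:\ \delta_j\leq1/q\},\qquad\delta_j=\norm{u_{z,\rho_j}-\Phi}_{L^2(B_1)}.
\end{equation*}
For $j\in\mathcal I$, \eqref{eqn:step} and \eqref{eqn:claim} give
\begin{equation*}
\delta_{j+1}-\delta_j\leq CW_j^{1/2}=C\left(W_j\eps_j^{1/q-1}\right)^{1/2}\left(\eps_j^{1-1/q}\right)^{1/2}\leq C_1\overline H_j(z).
\end{equation*}
Since $\Phi$ is a tangent map and $W_j\to0$, \eqref{eqn:step} also shows that $\liminf\delta_j=0$. Choose $J\geq q$ with $\delta_J+C_1\sum_{j\geq J}\overline H_j(z)\leq1/q$. By induction, every $j\geq J$ belongs to $\mathcal I$. Lemma \ref{lem:rate} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:stationary} (A) with $A=\Omega$ and $k=m-2\ell-1$. Strong subconvergence holds by Lemma \ref{lem:bound}, so all tangent maps are stationary. Let $\Phi$ be a tangent map which is $k$-symmetric with respect to $V$. If it were singular at a point $X\notin V$, it would be singular on $\{\lambda X+v:\lambda>0,\ v\in V\}$. This set has dimension $m-2\ell$, contradicting $\mathcal H^{m-2\ell}(\sing\Phi)=0$. So $\Phi$ is a regular $k$-cylinder. This proves all assertions but the last, with $\mathcal Z=\Omega\setminus\bigcup_q\mathcal G_q$.

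For the last assertion, consider the closed set $\mathcal G_q\cap\sing u$. At each of its points $\Phi_z$ is nonconstant by Lemma \ref{lem:eps}, so its axis $V_z$ is exactly the set of translations preserving it. As $\Phi_z$ depends continuously on $z$, so does $V_z$.

Let $z_i\neq z_i'$ be points of this set converging to $z$, and put $s_i=\abs{z_i-z_i'}$. Both $u_{z_i,s_i}$ and $u_{z_i',s_i}$ converge to $\Phi_z$ in $L^2_{loc}(\Real^m)$. Hence every limit of $(z_i'-z_i)/s_i$ is a translation preserving $\Phi_z$, and so lies in $V_z$. It follows that $\mathcal G_q\cap\sing u$ is locally the graph, over a compact subset of a $k$-plane, of a function satisfying the hypotheses of Whitney's $C^1$ extension theorem. It is therefore covered by countably many $k$-dimensional $C^1$ submanifolds.
\end{proof}

\begin{rem}
Suppose that all minimizing maps from $m$-dimensional domains into $N$ have singular sets of dimension at most $k$, for some integer $0\leq k<m-2\ell-1$. Tangent maps of minimizers are minimizing, by \cite{Lu} and Theorem \ref{thm:limit}. The same proof then gives uniqueness outside a set of dimension at most $k-1$.
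\end{rem}

\appendix

\section{Proof of Theorem \ref{thm:limit}}

Let $u_i\rightharpoonup u$ be minimizing biharmonic maps. By Lemmas \ref{lem:bound} and \ref{lem:eps}, the convergence is strong in $W^{2,2}_{loc}$ and smooth away from $\Sigma=\sing u$. Let $w\in W^{2,2}(\Omega,N)$ agree with $u$ outside a compact set $K$. We shall glue $w$ to $u_i$. As in Luckhaus' lemma \cite{Lu}, we interpolate only on a skeleton of low dimension. The change of variables that permits this in $W^{2,2}$ is modeled on the opening and thickening constructions of \cite{BL,BPV}.

Choose $\delta>0$ with $3\delta<\dist(K,\partial\Omega)$, and let $\Omega'$ be the $2\delta$-neighborhood of $K$. Passing to a subsequence, we assume that
\begin{equation}\label{eqn:fast}
\sum_i\norm{u_i-u}^2_{W^{2,2}(\Omega')}<\infty.
\end{equation}

\subsection{The energy near the singular set}

Let $\Sigma_\lambda$ be the $(3m\lambda)$-neighborhood of $\Sigma\cap\overline{\Omega'}$. We claim that
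\begin{equation}\label{eqn:small}
\int_{\Sigma_\lambda}\left(\abs{\nabla^2u}^2+\lambda^{-2}\abs{\nabla u}^2\right)\to0\qquad\text{as }\lambda\to0.
\end{equation}
By the Gagliardo--Nirenberg inequality, $\nabla u\in L^4_{loc}$. By Lemma \ref{lem:eps} and H\"older's inequality, $\int_{B_\lambda(z)}(\abs{\nabla^2u}^2+\abs{\nabla u}^4)\geq c\lambda^{m-4}$ for $z\in\Sigma\cap\overline{\Omega'}$. Vitali's covering lemma then gives
\begin{equation*}
\lambda^{-4}\abs{\Sigma_\lambda}\leq C\int_{\Sigma_\lambda}\left(\abs{\nabla^2u}^2+\abs{\nabla u}^4\right).
\end{equation*}
The right hand side tends to zero, because $\Sigma$ is closed and has measure zero. Since $\lambda^{-2}\abs{\nabla u}^2\leq\lambda^{-4}+\abs{\nabla u}^4$, \eqref{eqn:small} follows.

\subsection{A cut-off function and a change of variables}

For $\lambda$ much smaller than $\delta$, let $U$ be the union of the closed cubes of the grid $\lambda\mathbb Z^m$ that meet the $\delta$-neighborhood of $K$. We rescale so that $\lambda=1$. Then $\partial U$ is far from both $K$ and $\partial\Omega'$. The constants in this subsection depend only on $m$.

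Let $\mathcal S$ be the set of points having four coordinates in $\mathbb Z+\frac12$ and a fifth in $\mathbb Z$, and let $d=\dist(\cdot,\mathcal S)$. The set $\mathcal S$ is a periodic union of planes of codimension five, so the integrals of $d^{-4}$ over unit balls are uniformly bounded. Taking a small multiple of a regularized distance, we obtain a smooth function $\varrho$ on $\Real^m\setminus\mathcal S$ with
\begin{equation*}
cd\leq\varrho\leq\min(d,1)/100,\qquad\abs{\nabla^j\varrho}\leq Cd^{1-j}\quad(j=1,2).
\end{equation*}
For a standard mollifier $\eta$ supported in $B_1$, define
\begin{equation*}
t(X)=\varrho(X)^{-m}\int_U\eta\left(\frac{Y-X}{\varrho(X)}\right)dY.
\end{equation*}
Then $0\leq t\leq1$, $\abs{\nabla^jt}\leq Cd^{-j}$ for $j=1,2$, and $t$ equals the characteristic function of $U$ where $\dist(X,\partial U)>\varrho(X)$. By the Hardy and Rellich inequalities in $\Real^5$, multiplication by $t$ is bounded on $W^{2,2}(\Omega')$.

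Let $\theta:\Real\to[-1,1]$ be smooth, with $\theta(s)=\operatorname{sign}s$ for $\abs{s}\geq1$. Define $R:\Real^m\setminus\mathcal S\to\Real^m$ by
\begin{equation*}
R_\alpha(X)=n_\alpha+\frac12\,\theta\left(\frac{X_\alpha-n_\alpha}{\varrho(X)}\right),
\end{equation*}
where $n_\alpha$ is a point of $\mathbb Z+\frac12$ nearest to $X_\alpha$. This map is well defined and smooth, with $\abs{R(X)-X}\leq\sqrt m$ and $\abs{\nabla^jR}\leq Cd^{-j}$ for $j=1,2$. The coordinate $R_\alpha$ is an integer unless $\abs{X_\alpha-n_\alpha}<\varrho$.

If $0<t(X)<1$, some coordinate of $X$ is within $\varrho$ of an integer. At most three coordinates are then within $\varrho$ of $\mathbb Z+\frac12$, since otherwise $d\leq5\varrho$. Therefore
\begin{equation}\label{eqn:skeleton}
0<t(X)<1\quad\Longrightarrow\quad R(X)\text{ lies in the $3$-skeleton of the grid.}
\end{equation}

Let $\mathcal N_s$ be the $s$-neighborhood of $\{z\in\Sigma:\dist(z,\partial U)\leq m+2\}$. Choose cut-off functions with values in $[0,1]$ and derivatives bounded by $C$: one function $\chi_1$ equal to $1$ on $\mathcal N_{m+1}$ and supported in $\mathcal N_{m+2}$, and one function $\chi_2$ equal to $1$ on $\mathcal N_{m+3}$ and supported in $\mathcal N_{m+4}$. For $a\in B_c$ put
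\begin{equation*}
\Psi_a(X)=X+\chi_1(X)\big(R(X)-X\big)+\chi_2(X)\,a.
\end{equation*}
Here $c<1$ is so small that $c\abs{\nabla\chi_2}\leq1/2$. We have $\abs{\Psi_a(X)-X}\leq m$, and $\Psi_a$ is the identity outside $\mathcal N_{m+4}$.

For smooth $f$ and $j=1,2$ we have
\begin{equation}\label{eqn:average}
\int_{B_c}\int_{\mathcal N_{m+4}}\abs{\nabla^j(f\circ\Psi_a)}^2\,dX\,da\leq C\int_{\mathcal N_{3m}}\left(\abs{\nabla^2f}^2+\abs{\nabla f}^2\right).
\end{equation}
Indeed, on $\mathcal N_{m+3}$ the integrand is at most $Cd^{-4}(\abs{\nabla^2f}^2+\abs{\nabla f}^2)(\Psi_0(X)+a)$, and we integrate first in $a$. Outside $\mathcal N_{m+3}$, $\Psi_a$ agrees with the diffeomorphism $X+\chi_2a$, and we change variables. In the same way, the mean square $L^2$ norm of $f\circ\Psi_a$ is bounded by $C\norm{f}_{L^2}^2$. The set $\mathcal S$ is removable because it has codimension five. By approximation, if $f\in W^{2,2}(\Omega')$, then $f\circ\Psi_a\in W^{2,2}(\Omega')$ for almost every $a$, and the same estimates hold.

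\subsection{The comparison maps}

Define
\begin{equation*}
\tilde w_i=t\,(w\circ\Psi_a)+(1-t)\,(u_i\circ\Psi_a)=w\circ\Psi_a+(1-t)\,(u_i-u)\circ\Psi_a.
\end{equation*}
The second equality holds because $\Psi_a(X)\notin K$ where $t(X)<1$. The map $\tilde w_i$ equals $u_i$ outside a compact subset of $\Omega'$. By \eqref{eqn:fast} and \eqref{eqn:average}, $\tilde w_i\to w\circ\Psi_a$ in $W^{2,2}(\Omega')$ for almost every $a$.

We claim that for almost every $a$, $(u_i-u)\circ\Psi_a\to0$ in $L^\infty(\{0<t<1\})$. Let $0<t(X)<1$. If $\chi_1(X)<1$, then $\dist(X,\Sigma)\geq m+1$. So $\dist(\Psi_a(X),\Sigma)\geq1$, and we use the smooth convergence of $u_i$ away from $\Sigma$.

If $\chi_1(X)=1$, then by \eqref{eqn:skeleton} the point $\Psi_a(X)=R(X)+a$ lies in $P+a$, where $P$ is one of finitely many closed $3$-faces of the grid. By Sobolev's embedding in dimension three and Fubini's theorem, for almost every such pair $(X,a)$,
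\begin{equation*}
\abs{u_i-u}(\Psi_a(X))\leq C\sum_P\norm{u_i-u}_{W^{2,2}(P+a)}.
\end{equation*}
The right hand side tends to zero for almost every $a$, by \eqref{eqn:fast}. This proves the claim.

It follows that $\dist(\tilde w_i,N)\to0$ in $L^\infty$. Let $\Pi$ be the nearest point projection onto $N$. For large $i$, $w_i=\Pi(\tilde w_i)$ is a competitor for $u_i$. The maps $\tilde w_i$ are uniformly bounded and converge in $W^{2,2}$, so they also converge in $W^{1,4}_{loc}$. Hence $w_i\to w\circ\Psi_a$ in $W^{2,2}(\Omega')$. The minimality of $u_i$ gives, for almost every $a$,
\begin{equation*}
\int_{\Omega'}\abs{\Delta u}^2\leq\int_{\Omega'}\abs{\Delta(w\circ\Psi_a)}^2\leq\int_{\Omega'}\abs{\Delta w}^2+\int_{\mathcal N_{m+4}}\abs{\Delta(u\circ\Psi_a)}^2.
\end{equation*}
We average over $a$, apply \eqref{eqn:average}, and return to the original scale:
\begin{equation*}
\int_{\Omega'}\abs{\Delta u}^2\leq\int_{\Omega'}\abs{\Delta w}^2+C\int_{\Sigma_\lambda}\left(\abs{\nabla^2u}^2+\lambda^{-2}\abs{\nabla u}^2\right).
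\end{equation*}
Letting $\lambda\to0$ and using \eqref{eqn:small}, we obtain $E(u)\leq E(w)$.\qed

\end{document}
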